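\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\bS}{\overline{\mathcal S}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\nul}{nullity}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\begin{document}

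\title[Minimal two-spheres of prescribed index]{On the existence of minimal two-spheres of index one, two, three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every bumpy metric on the three-sphere admits embedded minimal two-spheres of Morse index exactly $1$, $2$, $3$ and $4$. If there is no stable minimal two-sphere, the sphere of index $k$ realizes the $k$th Simon--Smith width. We also find spheres of all four indices in every region cut out by stable minimal two-spheres. The main tool is an interpolation theorem for families of embedded spheres with any number of parameters.
\end{abstract}
\maketitle

\section{Introduction}

Simon and Smith \cite{Sm,CD} adapted the min-max method of Almgren and Pitts to sweepouts by surfaces of a fixed topological type, and found an embedded minimal two-sphere in every Riemannian three-sphere. By Hatcher's theorem \cite{Ha}, the space of embedded two-spheres in $\Sp^3$, with the very small spheres collapsed to a point, is modelled on $\RP^4$. There are therefore four natural min-max problems, with $k=1,2,3,4$ parameters. Morse theory predicts that the $k$th one yields a minimal sphere of index $k$. Index bounds of this kind were proposed by Pitts and Rubinstein \cite{PR}.

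For hypersurfaces of unrestricted topology, the analogous prediction is a theorem of Marques--Neves \cite{MN1,MN2} and Zhou \cite{Z}; see also Chodosh--Mantoulidis \cite{CM}. The lower bound on the index is proved there by cutting a piece out of a sweepout and gluing in a family of flat cycles. Such a family need not consist of spheres.

For spheres, the case $k=1$ is due to Ketover and Liokumovich \cite{KL}. They proved that for a bumpy metric the components of the one-parameter min-max limit have total index $1$, so that a minimal sphere of index $1$ exists; see also their work with Song \cite{KLS}. Since then the question of the \emph{number} of minimal spheres has been settled. Haslhofer--Ketover \cite{HK} found two for bumpy metrics, Wang--Zhou \cite{WZ1} found four, and the recent preprints \cite{Han,WZ2} give four for every metric. To our knowledge, the existence of a minimal sphere of index $2$, $3$ or $4$ in a general bumpy metric has remained open.

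In this paper we obtain all four indices. Minimal spheres are always understood to be embedded. A metric is \emph{bumpy} if no closed minimal surface has a nontrivial Jacobi field, which is a generic condition \cite{W1}.

\begin{thm}[Spheres of Prescribed Index]\label{main}
Every bumpy metric on $\Sp^3$ admits minimal two-spheres of index exactly $1$, $2$, $3$ and $4$.

More generally, suppose only that every stable minimal two-sphere in $(\Sp^3,g)$ is strictly stable. Then for each $k\in\{1,2,3,4\}$ there is a minimal two-sphere $\Sigma$ with
\begin{equation}\label{bounds}
\ind(\Sigma)\le k\le \ind(\Sigma)+\nul(\Sigma).
\end{equation}
\end{thm}

\begin{rmk}
The theorem is optimal in two respects. No further index can be added to the list, as there are bumpy metrics near the round one with exactly four minimal spheres \cite{W1}. Also, if degenerate stable spheres are allowed, then \eqref{bounds} can fail for each of $k=2,3,4$ (Proposition \ref{example}).
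\end{rmk}

Our next result concerns the min-max limit itself, and requires some definitions. All homology has $\Z_2$ coefficients, and $|S|$ denotes the area of $S$. Let $\cS$ be the space of smoothly embedded two-spheres in $\Sp^3$ with the smooth topology. Let $\cP$ be the set of points of $\Sp^3$, and put $\bS=\cS\cup\cP$. Convergence to a point means Hausdorff convergence with area tending to zero. The two sides of a sphere define a double cover of $\bS$, which is trivialized over $\cP$ by the small side. It determines a class $\alpha\in H^1(\bS,\cP)$.

A \emph{$k$-sweepout} is a continuous map $\Phi:(X,Z)\to(\bS,\cP)$ from a pair of finite complexes such that $\Phi^*\alpha^k\neq0$. The \emph{$k$th width} is
\[
\sigma_k(g)=\inf_{\Phi}\ \max_{x\in X}|\Phi(x)|,
\]
where $\Phi$ runs over all $k$-sweepouts. These are the widths of \cite{HK,WZ1}, with the convention that degenerate slices are points. For $k\le4$, the round spheres
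\begin{equation}\label{standard}
\{p\in\Sp^3: a_0+a_1p_1+\dots+a_kp_k=0\},\qquad a_0^2\le a_1^2+\dots+a_k^2,
\end{equation}
with $[a_0:\dots:a_k]\in\RP^k$, form a $k$-sweepout. Every sweepout contains a sphere that bisects the volume, since otherwise the smaller side would trivialize $\Phi^*\alpha$. Thus $0<\sigma_k<\infty$. Clearly $\sigma_k$ is continuous in $g$.

\begin{thm}[Index Bounds for the Four Widths]\label{widths}
Let $g$ be any metric on $\Sp^3$ and let $k\in\{1,2,3,4\}$. Suppose there is no stable minimal two-sphere of area at most $\sigma_k(g)$. Then $\sigma_k(g)$ is the area of a minimal two-sphere $\Sigma$ satisfying \eqref{bounds}. In particular, if $g$ is bumpy then $\ind(\Sigma)=k$.
\end{thm}

This applies to every metric of positive Ricci curvature. When stable spheres are present, we work in the regions that they bound. A \emph{punctured three-sphere} is a compact manifold obtained from $\Sp^3$ by removing the interiors of finitely many (possibly zero) disjoint closed balls.

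\begin{thm}[Manifolds with Stable Boundary]\label{boundary}
Let $N$ be a Riemannian punctured three-sphere whose boundary is minimal and stable. Suppose that every stable minimal two-sphere in $N$, including each boundary component, is strictly stable. Then for each $k\in\{1,2,3,4\}$ the interior of $N$ contains a minimal two-sphere satisfying \eqref{bounds}.
\end{thm}

\begin{cor}\label{count}
Suppose a bumpy three-sphere contains $n$ pairwise disjoint stable minimal two-spheres. Then for each $k\in\{1,2,3,4\}$ it contains $n+1$ pairwise disjoint minimal two-spheres of index $k$. In particular it contains at least $5n+4$ minimal two-spheres.
\end{cor}

For $n=1$, two spheres of index $1$ were found in \cite{KL}, and five spheres in all in \cite{WZ1}. The corollary gives nine.

\begin{rmk}
One question is left open. For a generic metric we show that the min-max limit for $\sigma_k$ has index $k$ whenever it is a single sphere with multiplicity one (Proposition \ref{generic}). If the limit has several components or higher multiplicity, we do not know for $k\ge2$ whether its total index is $k$, as it is for $k=1$ by \cite{KL}. The spheres of Theorem \ref{main} are then obtained from the widths of an auxiliary metric.
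\end{rmk}

The paper is organized as follows. Section \ref{sec:interp} states the Interpolation Theorem, describes its proof, and lists the results that we quote. In Section \ref{sec:thin} we contract families of balls with small boundary area, and in Section \ref{sec:round} we deduce the Interpolation Theorem. Section \ref{sec:index} contains the Deformation Theorem and the proof of Theorem \ref{widths}. Section \ref{sec:ends} treats manifolds with stable boundary. The remaining statements are proved in Section \ref{sec:app}.

\section{Interpolation}\label{sec:interp}

To bound the index from below, we must replace the part of a sweepout that passes near a minimal sphere by another family of embedded spheres. The slices in question are close to the minimal sphere only in a weak sense, and they may carry long thin tentacles that are knotted in a way that varies with the parameters.

\subsection{Families near an embedded sphere}
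Let $\mathbf F$ be the usual metric on varifolds. Let $\mathcal F(S,\Sigma)$ be the least volume of a mod $2$ chain bounded by $S+\Sigma$; this defines the flat topology. For $\Sigma\in\cS$ put
\[
U_r(\Sigma)=\{S\in\cS:\mathbf F(S,\Sigma)+\mathcal F(S,\Sigma)<r\}.
\]
This is an open subset of $\cS$, and it carries the smooth topology.

\begin{thm}[Interpolation]\label{interp}
Let $\Sigma$ be a smoothly embedded two-sphere in a Riemannian three-sphere. For every $j\geq1$ and $r>0$ there is $r'\in(0,r)$ such that the map $H_j(U_{r'}(\Sigma))\to H_j(U_r(\Sigma))$ is zero.
\end{thm}

The statement is invariant under diffeomorphisms and changes of metric, so we may take $\Sigma$ to be an equator of the round sphere. There we know all the minimal spheres, and min-max theory shows that the whole topology of the space of spheres is already present just above area $4\pi$. A Mayer--Vietoris argument then reduces the theorem to the following result. (Min-max theory in a model metric is also used to build deformations in \cite[Appendix A]{WZ2}.) Let $\cB$ be the space of smoothly embedded closed balls in $\Sp^3$, so that $\partial:\cB\to\cS$ is a double cover.

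\begin{prop}[Contracting Thin Balls]\label{thin}
For all $m\geq 0$ and $\delta>0$ there is $\eps>0$ with the following property. Let $\{\Omega_x\}_{x\in K}$ be a continuous family of balls in the round $\Sp^3$, where $K$ is a finite complex of dimension at most $m$. Suppose that $|\partial\Omega_x|<\eps$ and $\vol(\Omega_x)<\eps$ for all $x$. Then the family is homotopic to a family of round balls, through balls with boundary area less than $\delta$.
\end{prop}

This is a version with parameters of the quantitative Alexander theorem of \cite{KL}, in the case of small area. Hatcher's theorem lets us shrink each $\Omega_x$ inside itself, with no control on the area. We recover the control by first squeezing $\Omega_x$ almost onto a graph, in the spirit of the Federer--Fleming deformation and of Guth's bend-and-cancel argument \cite{Gu}. Our squeezing maps are parametrized by a convex set, and so they can be chosen continuously in $x$.

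\subsection{Results from the literature}
Let $\cH\subset\cB$ be the set of round hemispheres.

\begin{thm}[Hatcher \cite{Ha}]\label{hatcher}
The inclusions $\cH\subset\cB$ and $O(3)\subset\Diff(D^3)$ are homotopy equivalences.
\end{thm}

Given a metric on $\Sp^3$ and $L>0$, let $\cW_L$ be the set of varifolds $\sum m_i\Gamma_i$ of mass $L$, where the $\Gamma_i$ are pairwise disjoint minimal two-spheres and the $m_i$ are positive integers. Finite complexes will be given a cubical structure when necessary.

\begin{thm}[Wang--Zhou {\cite[Section 7]{WZ1}}]\label{wz}
Let $(Y,Y_0)$ be a pair of finite complexes and let $\Phi:Y\to\cB$ be continuous. Let $L$ be the infimum of $\max_Y|\partial\Phi'|$ over all $\Phi'$ homotopic to $\Phi$ relative to $Y_0$. If $L>\max_{Y_0}|\partial\Phi|$, then $\cW_L$ contains a varifold in which every unstable component has multiplicity one.
\end{thm}

For a continuous map $\Phi:X\to\bS$ from a finite complex, let $\Pi(\Phi)$ be the set of maps $x\mapsto\varphi_x(\Phi(x))$, where $\varphi:X\to\Diff(\Sp^3)$ is homotopic to the constant map $\mathrm{id}$. Let $L(\Phi)$ be the infimum of the maximal area over $\Pi(\Phi)$. We use the Simon--Smith theorem, with the genus bounds of \cite{Ke}, in the form given by Chu and Li \cite{CL}. Its varifold part is also Step 1 in the proof of \cite[Theorem 7.3]{WZ1}.

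\begin{thm}[Min-Max Theorem \cite{Sm,CL}]\label{minmax}
If $L=L(\Phi)>0$, then $\cW_L\neq\emptyset$. Suppose that $\cW_L=\{V\}$. Then for every $r>0$ there are $\Phi'\in\Pi(\Phi)$ and $\eta>0$ such that
\[
|\Phi'(x)|\ge L-\eta\quad\Longrightarrow\quad \mathbf F(\Phi'(x),V)<r .
\]
If $V$ is a single sphere $\Sigma$ with multiplicity one, the conclusion of this implication can be strengthened to $\Phi'(x)\in U_r(\Sigma)$.
\end{thm}

\begin{thm}[Local Min-Max Theorem, \cite{W2}, {\cite[Theorem 6.1]{MN2}}]\label{local}
Let $\Sigma$ be a nondegenerate minimal sphere of index $i$. There is a smooth family of diffeomorphisms $\{F_v\}_{v\in B}$, where $B\subset\R^i$ is the closed unit ball and $F_0=\mathrm{id}$, with the following properties. The function $v\mapsto|F_v(\Sigma)|$ has negative definite Hessian and attains its maximum at $0$. Moreover, $\max_{v\in B}|F_v(S)|\ge|\Sigma|$ whenever $\mathcal F(S,\Sigma)$ is sufficiently small.
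\end{thm}

\begin{thm}[Compactness \cite{CS,W4,Sh}]\label{compact}
Let $g_j\to g$ smoothly on $\Sp^3$, and let $\Sigma_j$ be $g_j$-minimal two-spheres of bounded area. A subsequence converges as varifolds to $m\Sigma$, where $\Sigma$ is a $g$-minimal two-sphere and $m$ is a positive integer. If $m=1$, the convergence is smooth. If $m\ge2$, then $\Sigma$ has a positive Jacobi field, and so it is stable and degenerate.
\end{thm}

\section{Contracting thin balls}\label{sec:thin}

In this section we prove Proposition \ref{thin}. We regard $\Sp^3$ as the unit sphere in $\R^4$ and put $I=[\frac15,\frac25]$.

\subsection{Squeezing maps}
Let $\mu_1,\dots,\mu_4$ be smooth probability densities supported in the interior of $I$. Put $f_i(u)=\operatorname{sign}(u)\int_0^{|u|}\mu_i$. For $s\in[0,1)$ define
\[
T_s(p)=\big((1-s)p_i+sf_i(p_i)\big)_{i=1}^4,\qquad \phi_s=\frac{T_s}{|T_s|}\Big|_{\Sp^3}.
\]
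The map $T_s$ is a diffeomorphism of $\R^4$. For $y\ne0$, the function $t\mapsto|T_s^{-1}(ty)|$ increases from $0$ to $\infty$ with positive derivative. Hence each ray from the origin meets $T_s(\Sp^3)$ once, transversally. It follows that $\phi_s$ is a diffeomorphism of $\Sp^3$, and $\phi_0=\mathrm{id}$.

Every $p\in\Sp^3$ has a coordinate with $|p_i|\ge\frac12$, so $|T_s|\ge\frac12$ on $\Sp^3$. The differential of $T_s$ is diagonal, with entries $1-s+s\mu_i(|p_i|)$. Suppose that at each point of a surface $S$ at most one of the numbers $\mu_i(|p_i|)$ is nonzero. Then at least three of the entries equal $1-s$, and we obtain
\begin{equation}\label{squeeze}
|\phi_s(S)|\le4(1-s)\int_S\Big(1+\sum_{i=1}^4\mu_i(|p_i|)\Big).
\end{equation}

\subsection{Choice of the densities}

\begin{lemma}\label{densities}
Let $\kappa>0$. If $\eps$ is small enough in terms of $m$ and $\kappa$, and $\{\Omega_x\}$ is as in Proposition \ref{thin}, then there are densities $\mu_{x,1},\dots,\mu_{x,4}$ as above, depending continuously on $x\in K$, such that
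\begin{enumerate}
\item for each $p\in\Omega_x$, at most one of the numbers $\mu_{x,i}(|p_i|)$ is nonzero;
\item $\int_{\partial\Omega_x}\mu_{x,i}(|p_i|)<\kappa$ for each $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i<j$ consider the compact set
\[
E_{ij}(x)=I^2\cap\{(|p_i|,|p_j|):p\in\Omega_x\}.
\]
Its measure is at most $2\eps$. Indeed, the projection $p\mapsto(p_i,p_j)$ is $1$-Lipschitz, its fibers over the open unit disk are circles, and it pushes the volume forward to $2\pi$ times Lebesgue measure. A fiber that meets $\Omega_x$ either meets $\partial\Omega_x$ or lies in $\Omega_x$. These two cases account for measure at most $\eps$ and $\eps/2\pi$ respectively.

For a closed interval $J\subset I$, put
\[
E_{ij}(x,J)=\{b\in I:(a,b)\in E_{ij}(x)\text{ for some }a\in J\}.
\]
The union of the sets $\{x\}\times E_{ij}(x,J)$ is compact. Thus the measure of $E_{ij}(x,J)$ is upper semicontinuous in $x$.

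For $i=1,\dots,4$ in turn, we construct a finite partition of unity $\{\rho_{i\nu}\}_\nu$ on $K$, closed intervals $J_{i\nu}$ in the interior of $I$, and densities $\mu_{i\nu}$ supported in $J_{i\nu}$. Each point of $K$ will lie in at most $m+1$ of the supports $K_{i\nu}=\spt\rho_{i\nu}$. For $x\in K_{i\nu}$ we require that
\begin{itemize}
\item[(a)] $J_{i\nu}$ is disjoint from $E_{li}(x,J_{l\nu'})$ whenever $l<i$ and $x\in K_{l\nu'}$;
\item[(b)] $E_{ij}(x,J_{i\nu})$ has measure less than $\sqrt\eps$ for every $j>i$;
\item[(c)] $\int_{\partial\Omega_x}\mu_{i\nu}(|p_i|)<\kappa$.
\end{itemize}
The densities $\mu_{x,i}=\sum_\nu\rho_{i\nu}(x)\mu_{i\nu}$ then satisfy (1) by (a), and (2) by (c).

Suppose the construction is complete for all $l<i$. Let $C\subset K\times I$ be the set of $(x,b)$ such that $x\in K_{l\nu'}$ and $b\in E_{li}(x,J_{l\nu'})$ for some $l<i$ and some $\nu'$. This set is compact. By (b), its fiber over any $x$ has measure at most $3(m+1)\sqrt\eps$.

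Fix $x_0\in K$. We choose $a$ in the interior of $I$ so that
\begin{itemize}
\item $(x_0,a)\notin C$;
\item $E_{ij}(x_0,\{a\})$ has measure less than $\sqrt\eps$ for every $j>i$;
\item the monotone function $u\mapsto|\partial\Omega_{x_0}\cap\{|p_i|\le u\}|$ is differentiable at $a$, with derivative less than $\kappa/2$.
\end{itemize}
The excluded values of $a$ have measure at most $3(m+1)\sqrt\eps+6\sqrt\eps+2\eps/\kappa$. This is less than $\frac15$ for small $\eps$, so the choice is possible.

Let $J$ be a short closed interval centered at $a$, of length $\ell$, and let $\mu\le2/\ell$ be a density supported in $J$. If $\ell$ is small, then $\{x_0\}\times J$ misses $C$, and (b) and (c) hold for $J$ and $\mu$ at $x_0$. These three conditions persist for $x$ in a neighborhood of $x_0$. Cover $K$ by finitely many such neighborhoods. Since $\dim K\le m$, there is a partition of unity whose supports refine this cover and have multiplicity at most $m+1$. This completes the inductive step.
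\end{proof}

\subsection{Proof of Proposition \ref{thin}}
Apply Lemma \ref{densities} with $\kappa=\delta/32$, taking also $\eps<\delta/8$. Let $\phi_{x,s}$ be the resulting squeezing maps. By (1), the estimate \eqref{squeeze} holds for $\phi_{x,s}$ and \emph{every} surface contained in $\Omega_x$.

We first find a homotopy $\Omega_{x,t}\subset\Omega_x$, $t\in[0,1]$, from $\Omega_x$ to a round ball. The parametrizations $D^3\to\Omega_x$ form a principal $\Diff(D^3)$-bundle over $K$, which reduces to $O(3)$ by Theorem \ref{hatcher}. So there are parametrizations $e_x:D^3\to\Omega_x$, defined continuously and locally on $K$, which differ on overlaps by orthogonal maps. The balls $e_x(\theta D^3)$, for $0<\theta\le1$, are then defined globally. For uniformly small $\theta$ they are smoothly close, after rescaling, to ellipsoids in normal coordinates at $e_x(0)$. Their boundaries are therefore radial graphs, and we shrink these radially to round spheres. We make the final radius so small that
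\begin{equation}\label{tiny}
4\Big(1+4\sup_{y,i}\|\mu_{y,i}\|_\infty\Big)|\partial\Omega_{x,1}|<\delta\quad\text{for all }x.
\end{equation}

By \eqref{squeeze} and the compactness of $K\times[0,1]$, there is $s_1<1$ such that $|\phi_{x,s_1}(\partial\Omega_{x,t})|<\delta$ for all $x$ and $t$. Now concatenate the three homotopies
\begin{align*}
&\phi_{x,s}(\Omega_x), && s\text{ from }0\text{ to }s_1,\\
&\phi_{x,s_1}(\Omega_{x,t}), && t\text{ from }0\text{ to }1,\\
&\phi_{x,s}(\Omega_{x,1}), && s\text{ from }s_1\text{ to }0.
\end{align*}
Along the first, the boundary area is less than $4(\eps+4\kappa)<\delta$. Along the second it is less than $\delta$ by the choice of $s_1$, and along the third by \eqref{squeeze} and \eqref{tiny}. \qed

\section{Deformation near an equator}\label{sec:round}

In this section we prove Theorem \ref{interp}. By Alexander's theorem, we may assume that the metric is round and that $\Sigma=\partial H$. Here $\Sp^3$ is the group of unit quaternions, and $H$ is the hemisphere centered at $1$. For small $r$, the map $\partial$ identifies $U_r(\Sigma)$ with
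\[
W_r=\{\Omega\in\cB:\mathbf F(\partial\Omega,\partial H)+\vol(\Omega\triangle H)<r\}.
\]
A hemisphere has volume $\pi^2$. For $\eta>0$ define the open sets
\begin{gather*}
\cA=\{\Omega\in\cB:|\partial\Omega|<4\pi+\eta\},\\
\cA_-=\{\Omega\in\cA:\vol(\Omega)<\pi^2+\eta\},\qquad
\cA_+=\{\Omega\in\cA:\vol(\Omega)>\pi^2-\eta\},
\end{gather*}
and put $\cN=\cA_-\cap\cA_+$. Note that $\cH\subset\cN$.

\begin{lemma}\label{mv}
The inclusion $\cH\subset\cA$ is a weak homotopy equivalence. The map $H_j(\cN)\to H_j(\cA_-)\oplus H_j(\cA_+)$ is injective for every $j$.
\end{lemma}

\begin{proof}
Let $\Phi:(D^n,\partial D^n)\to(\cB,\cA)$ with $n\geq1$, and let $L$ be its width relative to $\partial D^n$. Suppose $L\ge4\pi+\eta$. Then Theorem \ref{wz} applies. The minimal two-spheres of the round metric are the equators \cite{Al}, which are unstable and intersect one another. So $L=4\pi$, a contradiction.

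Hence $\Phi$ is homotopic relative to $\partial D^n$ to a map into $\cA$. Since $\cB$ is connected, $\cA\subset\cB$ is a weak homotopy equivalence. The first claim now follows from Theorem \ref{hatcher}.

In particular $H_{j+1}(\cN)\to H_{j+1}(\cA)$ is onto. So the connecting map in the Mayer--Vietoris sequence of $\cA=\cA_-\cup\cA_+$ vanishes, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{interp}]
Fix $j$ and a small $r$. As $\eta\to0$, the elements of $\cN$ approach $\cH$ uniformly in volume, by the equality case of the isoperimetric inequality and the compactness of sets of bounded perimeter. Since the perimeters converge as well, the boundaries approach equators as varifolds.

Let $c(\Omega)\in\Sp^3$ be the normalized center of mass of $\Omega$, and put $R(\Omega)=c(\Omega)^{-1}\Omega$. We fix $\eta$ so small that $R$ is a continuous map $\cN\to W_r$. Observe that $R(\cH)=\{H\}$.

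Let $\eps<\pi^2$ be given by Proposition \ref{thin} for $m=j$ and $\delta=4\pi$. Let $\psi_t$ be the conformal flow that contracts $H$ toward its center. Fix $t_1$ so that $\psi_{t_1}(H)$ has volume and boundary area less than $\eps$. By continuity, the following hold for all sufficiently small $r'$.
\begin{itemize}
\item[(a)] $W_{r'}\subset\cN$, and $R|_{W_{r'}}$ is homotopic in $W_r$ to the inclusion. (Move $c(\Omega)$ to $1$ along the short arc.)
\item[(b)] For $\Omega\in W_{r'}$ and $t\in[0,t_1]$ we have $\psi_t(\Omega)\in\cA_-$. Moreover, $\psi_{t_1}(\Omega)$ has volume and boundary area less than $\eps$.
\item[(c)] The same is true of the complementary balls, with the flow $\psi_{-t}$.
\end{itemize}

Let $z$ be a $j$-cycle in $W_{r'}$. Apply the flow in (b), and then Proposition \ref{thin}. During the second homotopy the boundary area stays below $4\pi$, so the volume never reaches $\pi^2$. We end with round balls of volume less than $\pi^2$, and we expand them concentrically to hemispheres. Thus $z$ is homologous in $\cA_-$ to a cycle $y_-$ in $\cH$. In the same way, (c) shows that $z$ is homologous in $\cA_+$ to a cycle $y_+$ in $\cH$.

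The cycles $y_-$ and $y_+$ are homologous in $\cA$, and hence in $\cH$ by Lemma \ref{mv}. So $z-y_-$ bounds both in $\cA_-$ and in $\cA_+$. By Lemma \ref{mv} again, it bounds in $\cN$. Using (a), we conclude that in $H_j(W_r)$
\[
[z]=R_*[z]=R_*[y_-]=0,
\]
because $R$ is constant on $\cH$ and $j\geq 1$.
\end{proof}

\section{The Deformation Theorem and index bounds}\label{sec:index}

We now combine the Interpolation Theorem with the strategy of Marques--Neves \cite{MN2}. Write $\bS^c$ for the set of elements of $\bS$ with area less than $c$. The next theorem says that a $k$-dimensional cycle can be pushed below a minimal sphere whose index is not $k$.

\begin{thm}[Deformation Theorem]\label{deformation}
Let $\Sigma$ be a nondegenerate minimal two-sphere of area $c$ and index $i$, and let $k\neq i$. Then for all sufficiently small $r$, the map
\[
H_k\big(\bS^c\cup U_r(\Sigma),\bS^c\big)\longrightarrow H_k\big(\bS,\bS^c\big)
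\]
is zero.
\end{thm}

\begin{proof}
Write $U_r=U_r(\Sigma)$. By excision, the first group is $H_k(U_r,U_r\cap\bS^c)$.

Let $\{F_v\}_{v\in B}$ be given by Theorem \ref{local}, and put $A_S(v)=|F_v(S)|$. If $S\to\Sigma$ as varifolds, then $A_S\to A_\Sigma$ in $C^2(B)$. So there is $r_1>0$ such that, for $S\in U_{r_1}$, the function $A_S$ is strictly concave and
\[
A_S<c\ \text{ on }\partial B,\qquad \max_BA_S\ge c.
\]
The maximum is attained at a unique interior point $v(S)$, which depends continuously on $S$.

For $r\le r_1$ let
\[
P_r=\{(S,v)\in U_r\times B:A_S(v)<c\}.
\]
This set contains $U_r\times\partial B$ and misses the graph of $S\mapsto v(S)$. By concavity, moving $v$ radially away from $v(S)$ is a deformation retraction of $P_r$ onto $U_r\times\partial B$. Therefore
\[
H_k(U_r\times B,P_r)\cong H_{k-i}(U_r),
\]
compatibly with inclusions as $r$ varies. (If $i=0$, then $P_r$ is empty.)

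The inclusion of $(U_r,U_r\cap\bS^c)$ in $(\bS,\bS^c)$ factors as
\[
(U_r,U_r\cap\bS^c)\to(U_r\times B,P_r)\subset(U_{r_1}\times B,P_{r_1})\to(\bS,\bS^c).
\]
Here the first map is $S\mapsto(S,0)$ and the last is $(S,v)\mapsto F_v(S)$. On $H_k$, the middle map is $H_{k-i}(U_r)\to H_{k-i}(U_{r_1})$. This is zero if $k<i$. If $k>i$, it is zero for small $r$ by Theorem \ref{interp}.
\end{proof}

Call a metric \emph{generic} if it is bumpy and the areas of its minimal two-spheres are linearly independent over $\Z$. Generic metrics are dense in the smooth topology \cite[Section 8]{MN2}. For such a metric, each $\cW_L$ has at most one element. By Theorem \ref{compact} and nondegeneracy, there are only finitely many minimal spheres below any area bound. So every bounded interval contains only finitely many $L$ with $\cW_L\ne\emptyset$.

\begin{prop}\label{generic}
Let $g$ be generic, let $k\in\{1,2,3,4\}$, and put $c=\sigma_k(g)$. Then $\cW_c$ consists of one varifold $V$, whose unstable components have multiplicity one. If $V$ is a single sphere $\Sigma$ with multiplicity one, then $\ind(\Sigma)=k$.
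\end{prop}

\begin{proof}
If $\Phi$ is a $k$-sweepout, then so is every element of $\Pi(\Phi)$. Hence $c$ is the infimum of the numbers $L(\Phi)$. By Theorem \ref{minmax} these lie in a locally finite set. So there is a $k$-sweepout $\Phi:(X,Z)\to(\bS,\cP)$ with $L(\Phi)=c$, and $\cW_c=\{V\}$ for some $V$.

The claim on multiplicities follows from Theorem \ref{wz} by the lifting argument of \cite{Z,WZ1}, which we recall. Take $r$ so small that $\cW_L=\emptyset$ for $L\in(c,c+r)$. Let $\Phi'$ and $\eta<c$ be as in Theorem \ref{minmax}. Subdivide $X$ so that the area of $\Phi'$ oscillates by less than $\eta/2$ on each cell. Let $Y$ be the union of the closed cells on which the area reaches $c-\eta/2$. Let $Y_0$ be the intersection of $Y$ with the union of the closed cells not contained in $Y$.

Fix a small ball $D$ whose closure misses $\spt V$. If $r$ is small, then for $x\in Y$ one side of $\Phi'(x)$ fills more than two thirds of $D$, by the relative isoperimetric inequality. This choice of side lifts $\Phi'|_Y$ to $\cB$. The width of the lift relative to $Y_0$ is less than $c+r$. It is at least $c$, since otherwise we would obtain a $k$-sweepout with all areas less than $c$. On $Y_0$ the area is less than $c$. By Theorem \ref{wz} this width equals $c$, and the unstable components of $V$ have multiplicity one.

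Now suppose that $V=\Sigma$ and $\ind(\Sigma)\ne k$. Take $r$ as in Theorem \ref{deformation}. By Theorem \ref{minmax}, there is a $k$-sweepout with image in $\bS^c\cup U_r(\Sigma)$. Hence there is a class $\xi\in H_k(\bS,\cP)$ that is represented in $\bS^c\cup U_r(\Sigma)$ and satisfies $\langle\alpha^k,\xi\rangle=1$.

By Theorem \ref{deformation}, the image of $\xi$ in $H_k(\bS,\bS^c)$ is zero. So $\xi$ is represented by a relative cycle in $(\bS^c,\cP)$. This cycle defines a $k$-sweepout whose maximal area is less than $c$, a contradiction.
\end{proof}

We also need the following standard fact; compare \cite[Lemma 3.4]{HK}.

\begin{lemma}\label{frankel}
If $\Gamma_1$ and $\Gamma_2$ are disjoint unstable minimal two-spheres in a Riemannian three-sphere, then there is a stable minimal two-sphere of area less than $|\Gamma_1|$.
\end{lemma}

\begin{proof}
Push $\Gamma_1$ and $\Gamma_2$ into the region between them, using the first eigenfunctions of their stability operators. This decreases their areas and produces a strictly mean convex copy of $\Sp^2\times[0,1]$. In this region, minimize area in the isotopy class of the boundary spheres. The class is homologically nontrivial, so the infimum is positive. By Meeks--Simon--Yau \cite{MSY}, it is realized by a union of stable minimal spheres with multiplicities.
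\end{proof}

\begin{proof}[Proof of Theorem \ref{widths}]
Choose generic metrics $g_j\to g$. For large $j$ there is no stable $g_j$-minimal sphere of area at most $\sigma_k(g_j)$. Otherwise Theorem \ref{compact} would give a stable $g$-minimal sphere of area at most $\sigma_k(g)$.

By Proposition \ref{generic} and Lemma \ref{frankel}, $\sigma_k(g_j)$ is then the area of a single $g_j$-minimal sphere $\Sigma_j$, which is nondegenerate of index $k$. A subsequence converges to $m\Sigma$, with $m|\Sigma|=\sigma_k(g)$. By hypothesis $\Sigma$ is unstable, so $m=1$ and the convergence is smooth.

The $k$th eigenvalue of the stability operator of $\Sigma_j$ is negative and the next one is positive. Passing to the limit gives \eqref{bounds}.
\end{proof}

\section{Manifolds with stable boundary}\label{sec:ends}

In this section we prove the following special case of Theorem \ref{boundary}.

\begin{prop}\label{core}
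Let $(N,g)$ be a punctured three-sphere with nonempty, strictly stable minimal boundary. Suppose that the interior of $N$ contains no stable minimal two-sphere. Then for each $k\in\{1,2,3,4\}$ it contains a minimal two-sphere satisfying \eqref{bounds}.
\end{prop}

We attach to each boundary component a long cylinder closed off by a cap, and apply Theorem \ref{widths} to the resulting three-sphere. Cylindrical ends were introduced by Song \cite{So}, and Wang--Zhou \cite{WZ1} used them with the first two widths. The additional point here is that all four widths stay bounded as the cylinders become long.

\subsection{Attaching the ends}
The graphs of multiples of the first eigenfunction of the stability operator foliate a collar $\partial N\times[0,t_0]$. Following the orthogonal trajectories of this foliation, we write
\[
g=f(y,t)^2dt^2+h_t,\qquad y\in\partial N.
\]
By strict stability, for small $t_0$ the area element of $h_t$ has positive $t$-derivative on $(0,t_0]$. The derivative vanishes at $t=0$. Put $G_t=f(y,t)^2ds^2+h_t$. For each fixed $t$, this is a metric on $\partial N\times\R$.

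Fix a smooth function $\tau:\R\to(0,\infty)$ with $0<\tau'\le1$, such that $\tau(s)=s$ for $s\ge1$ and $\tau'(s)\to0$ as $s\to-\infty$. Fix $\lambda_0>1/t_0$, and for $\lambda\ge\lambda_0$ put $\tau_\lambda(s)=\tau(\lambda s)/\lambda$. Replace the collar by $\partial N\times[-\lambda,t_0]$, with the metric
\[
g_\lambda=G_{\tau_\lambda(s)} .
\]
It agrees with $g$, under the identification $s=t$, where $s\ge1/\lambda$.

To define the caps, let $\chi$ and $w$ be functions of $u=s+\lambda\le0$ as follows. The cutoff $\chi$ equals $1$ for $u\ge-1$ and $0$ for $u\le-2$. The function $w$ is positive and nondecreasing, equals $1$ near $u=0$, and satisfies $w'=C_0w$ for $u\le-1$. For $s\le-\lambda$ set
\[
g_\lambda=\big(\chi f(y,\tau_\lambda)^2+(1-\chi)C_0^2w^2\big)ds^2+w^2\big(\chi h_{\tau_\lambda}+(1-\chi)h_{\mathrm{round}}\big).
\]
For $u\le-2$ this is the flat metric $dw^2+w^2h_{\mathrm{round}}$, so each end closes up smoothly at a point. We obtain a Riemannian three-sphere $(M_\lambda,g_\lambda)$.

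Take $C_0$ large, independently of $\lambda$. Then the area element of the slices has positive $s$-derivative for all $s\le t_0$. By the maximum principle, every closed minimal surface in $M_\lambda$ meets the compact set
\[
N_0=N\setminus(\partial N\times[0,t_0)).
\]

\subsection{A uniform bound for the widths}
A round sphere that runs along one of the cylinders would have large area. The next lemma deforms all round spheres at once so that this does not happen.

\begin{lemma}\label{tilt}
There is a constant $C$ with the following property. For every $\theta>0$ there is a $C^1$ diffeomorphism $\Psi$ of $\R^3$, supported in $\{1\le|x|\le4\}$, such that for every round sphere or plane $S$,
\[
|\Psi(S)\cap\{|x|\le5\}|\le C,\qquad
\int_{\Psi(S)\cap\{2\le|x|\le3\}}\big|\nabla^{\Psi(S)}|x|\big|\le\theta .
\]
\end{lemma}

\begin{proof}
Let $\omega:\mathbb C\cup\{\infty\}\to\Sp^2$ be inverse stereographic projection,
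\[
\omega(z)=\frac{(2\operatorname{Re}z,\,2\operatorname{Im}z,\,|z|^2-1)}{|z|^2+1}.
\]
Put $\zeta(r)=r+\sqrt{-1}\,r^2$. Let $\beta(r)=(r-1)^2(4-r)^2$ on $[1,4]$, and $\beta=0$ elsewhere. For $a\ge0$ define
\[
\Psi_a(r\,\omega(z))=r\,\omega\Big(\zeta(r)+\big(1+a\beta(r)\big)\big(z-\zeta(r)\big)\Big).
\]
This is a $C^1$ diffeomorphism, which acts on each sphere $\{|x|=r\}$ by a M\"obius map.

The surfaces $\Psi_a(S)$, as $a$ and $S$ vary, form a semialgebraic family. So the number of points in which one of them meets a line is uniformly bounded whenever it is finite. Crofton's formula gives the first estimate, with $C$ independent of $a$.

By the coarea formula, the integral in the second estimate equals
\begin{equation}\label{slices}
\int_2^3\operatorname{length}\big(\Psi_a(S)\cap\{|x|=r\}\big)\,dr .
\end{equation}
For all but at most one $r$, the slice is a round circle, a point or empty, and so it has length at most $6\pi$. We show that \eqref{slices} tends to zero as $a\to\infty$, uniformly in $S$.

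Let $a_j\to\infty$ and let $S_j=\{q_j=0\}$, where each $q_j$ has the form $b_0|x|^2+b\cdot x+b_4$. After normalizing and passing to a subsequence, $q_j\to q\ne0$. Denoting the coefficients of $q$ by the same letters, we have
\begin{multline*}
(1+r^2+r^4)\,q\big(r\,\omega(\zeta(r))\big)\\
=(b_0r^2+b_4)(1+r^2+r^4)+2b_1r^2+2b_2r^3+b_3(r^5+r^3-r).
\end{multline*}
Inspecting the coefficients of $r^6,1,r,r^2,r^3$ in turn shows that this polynomial is not identically zero. Hence for all but finitely many $r\in[2,3]$, the surfaces $S_j$ avoid a fixed neighborhood of $r\,\omega(\zeta(r))$ when $j$ is large. For such $r$, the slices of $\Psi_{a_j}(S_j)$ are empty or shrink to the point $r\,\omega(\infty)$, so their lengths tend to zero. Dominated convergence completes the proof.
\end{proof}

\begin{lemma}\label{bounded}
There is $\Lambda<\infty$ such that $\sigma_k(g_\lambda)\le\Lambda$ for all $\lambda\ge\lambda_0$ and $k\le4$.
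\end{lemma}

\begin{proof}
Identify $M_\lambda$ with $M_{\lambda_0}$ by reparametrizing $s$ on the cylinders $\{-\lambda\le s\le0\}$ and translating $s$ on the caps. Next identify $M_{\lambda_0}$ with $\Sp^3$ in the following way. For each end we choose a round ball, disjoint from the others, with M\"obius coordinates $\{|x|\le5\}$. We require that the cap be $\{|x|\le2\}$, that the cylinder be $\{2\le|x|\le3\}$, and that the slices of the cylinder be the spheres $\{|x|=r\}$. This is possible because orientation preserving embeddings of finitely many disjoint balls in $\Sp^3$ are unique up to ambient isotopy.

With constants independent of $\lambda$, we then have $g_\lambda\le Cg_{\mathrm{round}}$ outside the cylinders, and $g_\lambda\le C(g_{\mathrm{round}}+\lambda^2\,d|x|^2)$ on them. So every surface $S$ satisfies
\[
|S|_{g_\lambda}\le C|S|_{g_{\mathrm{round}}}+C\lambda\sum_{\text{ends}}\int_{S\cap\{2\le|x|\le3\}}\big|\nabla^S|x|\big| .
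\]

Apply Lemma \ref{tilt} with $\theta=1/\lambda$ in each of the balls. We obtain a $C^1$ diffeomorphism of $\Sp^3$ that takes every round sphere to a surface whose $g_\lambda$-area is bounded independently of $\lambda$. A smooth diffeomorphism sufficiently close to it in $C^1$ changes these areas by a factor of at most $2$. It takes the family \eqref{standard} to a $k$-sweepout with the required bound.
\end{proof}

\subsection{Minimal surfaces of bounded area avoid the ends}
The following argument is adapted from \cite{So}.

\begin{lemma}\label{confine}
For all large $\lambda$, every closed connected minimal surface in $M_\lambda$ of area at most $\Lambda$ is disjoint from $\{s\le1/\lambda\}$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma_\lambda$ are counterexamples for a sequence $\lambda\to\infty$. Outside the caps, the metrics $g_\lambda$ are uniformly positive and uniformly bounded in $C^1$. So there the $\Gamma_\lambda$ have bounded mean curvature with respect to a fixed smooth metric with product ends.

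The $\Gamma_\lambda$ are connected, meet $N_0$, and have bounded area. By the monotonicity formula they remain in a fixed compact subset of $N\cup(\partial N\times(-\infty,0])$. By Allard's compactness theorem a subsequence converges to an integral varifold $V$, and by monotonicity the supports converge in the Hausdorff sense. Thus $\spt V$ is connected, meets $N_0$, and meets $\{s\le0\}$ in some end. Let $s_*\le0$ be the minimum of $s$ on $\spt V$ in this end, and let $S_*$ be the slice $\{s=s_*\}$ of this end.

We claim that, near $S_*$, the varifold $V$ is stationary for a smooth metric in which $S_*$ is minimal. If $s_*<0$, then $g_\lambda\to G_0$ in $C^1$ near $S_*$, and $S_*$ is totally geodesic for $G_0$. So the claim holds in this case.

If $s_*=0$, extend $g$ smoothly across $S_*$, and let $X$ be a vector field supported near $S_*$. The metrics $g_\lambda$ and $g$ agree for $s\ge1/\lambda$. The part of $\Gamma_\lambda$ in this end with $s\le1/\lambda$ converges uniformly to $S_*$. On that part we have $g_\lambda-g=o(1)$ and
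\[
\mathcal L_Xg_\lambda-\mathcal L_Xg=(\tau_\lambda'-1)\,(Xs)\,\dot G+o(1),\qquad \dot G=\partial_tG_t|_{t=0}.
\]
Since $\Gamma_\lambda$ is $g_\lambda$-minimal, the first variation of $V$ with respect to $g$ satisfies
\[
|\delta V(X)|\le C\int_{\{p\in S_*\}}|\tr_P\dot G|\,dV(p,P).
\]
As $V$ is rectifiable, $P=T_pS_*$ for $V$-almost every $(p,P)$ with $p\in S_*$. For these planes $\tr_P\dot G=0$, because $S_*$ is minimal. This proves the claim.

Near $S_*$, the support of $V$ lies on one side of $S_*$ and touches it. The maximum principle for stationary integral varifolds \cite{W3} states that $V$ is then the sum of a varifold with support $S_*$ and a varifold whose support is disjoint from $S_*$. This is impossible, since $\spt V$ is connected and meets $N_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Take $\Lambda$ from Lemma \ref{bounded}, and take $\lambda$ large. By Lemma \ref{confine}, every minimal sphere in $M_\lambda$ of area at most $\Lambda$ lies in an open subset of the interior of $N$ on which $g_\lambda=g$. In particular no such sphere is stable. Since $\sigma_k(g_\lambda)\le\Lambda$, Theorem \ref{widths} applies to $M_\lambda$. The sphere that it produces lies in the same open set, so it is $g$-minimal, with the same index and nullity.
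\end{proof}

\section{Applications}\label{sec:app}

To prove Theorem \ref{boundary}, we find a region to which Proposition \ref{core} applies. We use a version of the finiteness of nested stable surfaces from \cite{KL}; compare also the construction of cores in \cite{KLS}.

\begin{lemma}[Nested Stable Spheres]\label{nested}
Let $N$ be as in Theorem \ref{boundary}. There is no infinite sequence $\Sigma_1,\Sigma_2,\dots$ of pairwise disjoint stable minimal spheres in $N$ such that $\Sigma_j$ separates $\Sigma_{j-1}$ from $\Sigma_{j+1}$ for every $j\ge2$.
\end{lemma}

\begin{proof}
Suppose there is such a sequence. Regard $N$ as a subset of $\Sp^3$, and extend its metric smoothly. For $i<j$, let $R$ be the region between $\Sigma_i$ and $\Sigma_j$. Its volume tends to zero as $i\to\infty$, uniformly in $j$.

By Schoen's estimate \cite{Sc}, the spheres have uniformly bounded curvature. So each point of $\partial R$ is the center of a graphical disk of uniform size. Since $\partial R$ is embedded, its tangent planes at two points at a small distance $\theta$ from each other make an angle of at most $C\sqrt\theta$.

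Fix a small $\theta$. We claim that, for large $i$, the inward normal geodesic from any $p\in\partial R$ meets $\partial R$ again within distance $\theta$. If it does not, let $q$ be its point at distance $\theta/2$ from $p$. A sheet of $\partial R$ passing within $\theta/4$ of $q$ would be almost perpendicular to the geodesic, and would cross it within distance $\theta$ of $p$. So $B_{\theta/4}(q)\subset R$, which is impossible for large $i$.

The first return is almost orthogonal. Hence the first return map $\Sigma_i\to\partial R$ is a local diffeomorphism with Jacobian at most $2$. A shortest path in $R$ from $\Sigma_i$ to $\Sigma_j$ is one of these normal geodesics. By connectedness, the map therefore takes $\Sigma_i$ onto $\Sigma_j$. Thus $|\Sigma_j|\le2|\Sigma_i|$ for a fixed large $i$ and all $j>i$.

By Theorem \ref{compact}, a subsequence converges to a multiple of a stable minimal sphere $\Sigma\subset N$. By hypothesis $\Sigma$ is nondegenerate, so the convergence is smooth. But a smooth limit of distinct minimal surfaces has a nontrivial Jacobi field, a contradiction.
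\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
If $N=\Sp^3$ and there is no stable minimal sphere, we apply Theorem \ref{widths}. Otherwise, consider the compact connected domains in $N$ whose boundary is a nonempty union of stable minimal spheres. At least one such domain exists, and each is a punctured three-sphere by Alexander's theorem. By Proposition \ref{core}, it suffices to find one with no stable minimal sphere in its interior.

Suppose there is none. Choose a domain with the least number $b$ of boundary components. A stable sphere in its interior cuts it into two domains, with $b+2$ boundary components in total. So $2b\le b+2$, that is, $b\le2$.

If $b=1$, we pass to the ball bounded by the new sphere and repeat. If $b=2$, both pieces have exactly two boundary components. We then pass to the piece adjacent to one fixed boundary sphere and repeat. In both cases we obtain a sequence of spheres that contradicts Lemma \ref{nested}.
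\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{count}]
The second statement of Theorem \ref{main} is the case $N=\Sp^3$ of Theorem \ref{boundary}. For a bumpy metric the nullity vanishes, so \eqref{bounds} says that the index is $k$.

For the corollary, the $n$ stable spheres cut $\Sp^3$ into $n+1$ punctured three-spheres. We apply Theorem \ref{boundary} to each of them.
\end{proof}

Finally, we show that the hypothesis on stable spheres in Theorem \ref{main} cannot be omitted.

\begin{prop}\label{example}
There is a metric on $\Sp^3$ in which every minimal two-sphere either has index $0$ and nullity $1$, or has index at least $5$. In this metric no minimal two-sphere satisfies \eqref{bounds} for $k=2$, $3$ or $4$.
\end{prop}

\begin{proof}
Take a smooth metric $dt^2+w(t)^2h_{\mathrm{round}}$ on $\Sp^3$ with $w=1$ on $[-\ell,\ell]$, where $2\ell>5\pi$. We require that $w'>0$ for $t<-\ell$ and $w'<0$ for $t>\ell$. The slices with $|t|\le\ell$ are minimal, with index $0$ and nullity $1$.

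Let $\Gamma$ be any other minimal sphere. By the maximum principle, $\max_\Gamma t>\ell$ and $\min_\Gamma t<-\ell$. On $\Gamma\cap\{|t|<\ell\}$ the function $t$ is harmonic, and $\Ric(\nu,\nu)=|\nabla^\Gamma t|^2$, where $\nu$ is the unit normal. So the flux $\int_{\Gamma\cap\{t=u\}}|\nabla^\Gamma t|$ equals a constant $c_0>0$ for almost every $u\in(-\ell,\ell)$.

Let $\varphi$ be a Lipschitz function supported in $[-\ell,\ell]$. By the coarea formula, the second variation of $\Gamma$ in the direction $\varphi(t)\nu$ is at most
\[
\int_\Gamma(\varphi'^2-\varphi^2)\,|\nabla^\Gamma t|^2=c_0\int_{-\ell}^\ell(\varphi'^2-\varphi^2)\,du .
\]
Since $2\ell>5\pi$, this is negative definite on the span of the first five Dirichlet eigenfunctions of $[-\ell,\ell]$. Hence $\ind(\Gamma)\ge5$.
\end{proof}

\end{document}
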